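\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\na}{\nabla}
\newcommand{\pl}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bS}{\mathbb S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bg}{\mathbf g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathscr E}
\newcommand{\sT}{\mathscr T}
\DeclareMathOperator{\dv}{div}
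\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[A viscous gas expanding into vacuum]{Global Existence and Asymptotic Rigidity for the Vacuum Free Boundary Problem of the Compressible Navier--Stokes Equations with Constant Viscosities in 2D and 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions, without symmetry, of the vacuum free boundary problem for the isentropic Navier--Stokes equations in dimensions $n=2,3$, with constant positive shear and bulk viscosities and no confining force. The initial domain is any smooth bounded domain. The Reynolds number is small and the data are close in $L^2$ to a uniform dilation. The density may jump at the boundary or vanish at any power rate; in particular, physical vacuum is allowed. The gas expands at the sub-linear rate $t^{1/(n\ga)}$. After rescaling and rotation, its density tends to a constant and its domain converges to a limit close to the initial one. We prove this when $\ga<1+2/n$ or the angular momentum vanishes, and we show that this asymptotic behavior is impossible in the remaining case.
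\end{abstract}
\maketitle

\section{Introduction}
A viscous isentropic gas surrounded by vacuum in $\mathbb R^n$, $n=2,3$, is governed by
\begin{subequations}\label{ns}
\begin{align}
&\pl_t\rho+\dv(\rho u)=0,\qquad \rho(\pl_tu+u\cdot\na u)=\dv\mathbb T &&\text{in }\Omega(t),\\
&\mathbb T\cN=0,\qquad \mathcal V(\Gamma(t))=u\cdot\cN &&\text{on }\Gamma(t)=\pl\Omega(t),\\
&(\rho,u)=(\rho_0,u_0) &&\text{on }\Omega(0)=\Omega .
\end{align}
\end{subequations}
The unknowns are the density $\rho>0$, the velocity $u$ and the domain $\Omega(t)$, whose boundary has outer normal $\cN$ and normal speed $\mathcal V$. The stress is
\[
\mathbb T=S(\na u)-\rho^\ga I,\qquad S(G)=\mu(G+G^T)+\lambda(\tr G)I,
\]
with constants $\ga>1$, $\mu>0$ and $\zeta:=\lambda+2\mu/n>0$. The initial density may be positive up to $\Gamma=\pl\Omega$, or it may vanish there. The main example of the second kind is the physical vacuum of \cite{Liu}, where $\rho_0^{\ga-1}$ is comparable to the distance to $\Gamma$.

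If inertia is neglected, \eqref{ns} has explicit solutions of every shape. For $\delta>0$ put
\begin{equation}\label{a}
\ka=\frac1{n\ga},\qquad t_*=\frac{\zeta}{\ga\delta^\ga},\qquad a(t)=\Big(1+\frac t{t_*}\Big)^{\ka}.
\end{equation}
The fields $\rho=\delta a^{-n}$ and $u=(a'/a)x$ on $a(t)\Omega$ have $\mathbb T\equiv0$, because the bulk viscous stress cancels the pressure. It is natural to ask whether \eqref{ns} has global solutions without symmetry, and whether these dilations describe them for large time.

Local existence is known from \cite{SV} for a density jump, and from \cite{GWW,LY1} for densities that vanish at the boundary. Global solutions have been obtained in one dimension \cite{LXY,Z15}, in spherical symmetry \cite{KLL,XL}, and near an equilibrium maintained by a positive exterior pressure \cite{ZZ}. When $\zeta=0$, dilations produce no viscous stress and linear expansion is possible; see \cite{LY2} and the survey in \cite{HXY}. Viscosities that vanish with the density have been treated in spherical symmetry in \cite{CZZ,HXY}. Very recently, Zhang, Zhao and Zhu \cite{ZZZ} removed the symmetry for viscosities proportional to $\rho^m$, $m>1$. Their solutions expand linearly, like the inviscid ones of \cite{HJ,SS}. For constant viscosities with $\zeta>0$, we know of no global existence result for \eqref{ns} without symmetry.

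We answer both questions for data of small Reynolds number that are close in $L^2$ to a dilation. The gas behaves like a dilating rigid body, which may tumble. It does not become round: every smooth shape is approximated by limit shapes. The centrifugal stress is of order $a^{-n-2}$ and the pressure is of order $a^{-n\ga}$. Accordingly, a rotating gas can behave in this way only if $\ga<1+2/n$, and we prove that this is the exact threshold.

There are two main difficulties. First, all changes of shape are neutral, so the displacement does not decay. We bound it by integrating a velocity that decays at an integrable rate, a technique used by Zeng \cite{Z25} for the damped Euler equations. Second, a density that vanishes on $\Gamma$ is never uniformly close to a constant. It forms a layer which collapses onto the boundary in the rescaled variables. In this layer the rescaled velocity gradient stays of order one, and the Lagrangian map degenerates. Its Lipschitz norm and that of its inverse therefore cannot serve as the basis of a perturbation argument.

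We differentiate instead along a family of material surfaces, in the manner of \cite{Ch,H2}; conormal derivatives were also used for the local theory in \cite{GWW}. The tangential velocity gradient, the traction on these surfaces and the effective viscous flux of \cite{H1} have one more normal derivative than the density. They control the geometry of the surfaces, and they decay uniformly. To prove this decay we show that the conormal norm of order $k$ grows at most like a power of $t$ whose exponent is \emph{independent of $k$}. We then interpolate with the decay of the physical energy, as in \cite{TV,GT}.

Section \ref{s2} introduces the rescaled problem and states the results. Section \ref{s3} proves global existence. Section \ref{s4} treats the asymptotic behavior and the threshold. The Appendix contains interpolation inequalities and the local theory.

\section{Reformulation of the problem and main results}\label{s2}
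We write $(\na f)_{ij}=\pl_jf^i$ and $f\wedge g=f\otimes g-g\otimes f$, and sum over repeated indices. Let $\Omega$ be a smooth bounded connected open set, let $d=\operatorname{dist}(\cdot,\Gamma)$, and choose $d_0>0$ so that $d$ is smooth on $\{d\le4d_0\}$. Fix $\phi_0\in C^\infty(\overline\Omega)$ with $\phi_0=d$ on $\{d\le3d_0\}$ and $\phi_0>3d_0$ elsewhere. Fix $\chi\in C^\infty(\mathbb R)$ that vanishes on $(-\infty,d_0]$ and is positive on $(d_0,\infty)$. Set
\[
N_0=\frac{\na\phi_0}{(|\na\phi_0|^2+\chi(\phi_0))^{1/2}},\qquad T_i=\pl_i-N_{0i}\,N_0\cdot\na\quad(1\le i\le n).
\]
The fields $T_i$ are tangent to the level sets of $d$ on $\{d\le d_0\}$ and span $\mathbb R^n$ elsewhere. For a word $\al=(\al_1,\dots,\al_k)$ we put $|\al|=k$ and $T^\al=T_{\al_1}\cdots T_{\al_k}$.

Write $\rho_0=\delta\vr_0$ and $u_0=t_*^{-1}U_0$, and denote points of $\Omega$ by $z$. After a translation and a Galilean boost, $\int\vr_0z\,dz=\int\vr_0U_0\,dz=0$. Given any sequence $(M_k)_{k\ge0}$, we assume that $\log\vr_0\in L^\infty_{\rm loc}(\Omega)$ and
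\begin{equation}\label{data}
\vr_0\le M_0,\qquad \|T^\al\log\vr_0\|_{L^\infty}\le M_{|\al|}\ \ (|\al|\ge1),\qquad \|T^\al(U_0,\na U_0)\|_{L^\infty}\le M_{|\al|}\ \ (|\al|\ge0).
\end{equation}
The size of the perturbation is
\[
\fe=\delta+\|\vr_0-1\|_{L^2(\Omega)}+\|\vr_0-1\|_{L^\infty(\{d>d_0\})}+\|U_0-\ka z\|_{L^2(\Omega)}.
\]

A \emph{regular solution} on $[0,T)$ is a flow $x(t,z)$ with $x(0,z)=z$ and $\pl_tx(0,z)=u_0$ which has the following properties.
\begin{itemize}
\item On compact subintervals of $[0,T)$, the maps $x(t,\cdot)$ are uniformly bi-Lipschitz, $\pl_tx\in L^2_tW^{1,\infty}$ and $\sqrt{\rho_0}\,\pl_tx\in C_tL^2$.
\item On compact subintervals of $(0,T)$, all $\pl_t^jT^\al(x,\na x)$ are bounded.
\item With $\Omega(t)=x(t,\Omega)$, $\rho\circ x=\rho_0/\det\na x$ and $u\circ x=\pl_tx$, we have for $t>0$
\[
\int_{\Omega(t)}\rho(\pl_tu+u\cdot\na u)\cdot\psi+\mathbb T:\na\psi\,dx=0\qquad\text{for all }\psi\in H^1(\Omega(t)).
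\]
\end{itemize}
Momentum and the angular momentum $\mathcal L=\int\rho\,u\wedge x\,dx$ are conserved.

We pass to a dilating and rotating frame. Let $\widehat W(t)$ be the skew matrix with $\widehat W\widehat\cI+\widehat\cI\widehat W=\mathcal L$, where $\widehat\cI=\int\rho\,x\otimes x\,dx$. Define the rotation $Q(t)$ by $Q'=\widehat WQ$, $Q(0)=I$, and put $W=(t_*+t)Q^T\widehat WQ$. Set
\begin{equation}\label{change}
x=aQy,\qquad \rho=\delta a^{-n}\vr,\qquad u=\frac{a}{t_*+t}\,Q(\ka y+Wy+v).
\end{equation}
We use a slow time $\tau$, a Reynolds number $\ep$ and a fast time $s$:
\[
\tau=\log\Big(1+\frac t{t_*}\Big),\qquad \ep=\ep_0e^{-\beta\tau},\qquad s=\int_0^\tau\frac{d\tau}\ep,
\]
where $\ep_0=(\ga/\zeta)^2\delta^{\ga+1}$ and $\beta=1+(n-2)\ka$. The rescaled flow is $\eta=a^{-1}Q^Tx$. It satisfies $\pl_\tau\eta=v\circ\eta$, and we write $\Omega_s=\eta(s,\Omega)$. Let
\[
\bS=(\ga/\zeta)S,\qquad (\mu',\lambda')=(\ga/\zeta)(\mu,\lambda),\qquad \nu=2\mu'+\lambda'>0,\qquad D=\pl_s+\ep v\cdot\na_y.
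\]
Then \eqref{ns} becomes
\begin{subequations}\label{sys}
\begin{align}
&D\vr=-\ep\vr\dv v,\qquad \vr(Dv+\cR)=\dv\sigma\ \text{ in }\Omega_s,\qquad \sigma\cN=0\ \text{ on }\pl\Omega_s,\\
&\sigma=\bS\na v-qI,\qquad q=\vr^\ga-1,\qquad \cR=B_1v+B_0y,\\
&B_1=\ep\big((2\ka-1)I+2W\big),\qquad B_0=\pl_sW+\ep\big((\ka-1)I+W\big)(\ka I+W).
\end{align}
\end{subequations}
The choice of frame gives
\begin{equation}\label{mom}
\int_{\Omega_s}\vr v\,dy=0,\qquad\int_{\Omega_s}\vr\,v\wedge y\,dy=0.
\end{equation}

Let $\phi=\phi_0\circ\eta^{-1}$, let $\vt$ be the indicator function of $\{\phi>d_0\}$, and define
\[
N=\frac{\na\phi}{(|\na\phi|^2+\chi(\phi))^{1/2}},\qquad P=I-N\otimes N,\qquad Z_i=P_{ij}\pl_j,\qquad Z_0=D.
\]
Words in $Z$ have letters in $\{0,\dots,n\}$, and the nonzero letters are called spatial. The symbol $Zf$ stands for $(Z_1f,\dots,Z_nf)$. For $s\ge2$ we use norms on the unit window $\mathcal O_s=\{(s',y):s-1<s'<s,\ y\in\Omega_{s'}\}$:
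\[
\|f\|_k(s)=\max_{|\al|\le k}\|Z^\al f\|_{L^2(\mathcal O_s)},\qquad |f|_k(s)=\max_{|\al|\le k}\|Z^\al f\|_{L^\infty(\mathcal O_s)}.
\]
Finally, set
\[
F=\nu\dv v-q,\qquad \cG=(v,Zv,\sigma N,F),\qquad h(s)=|\cG|_1+|\vt q|_1 .
\]

\begin{thm}\label{main}
Let $n=2,3$ and assume \eqref{data}. Suppose that $\ga<1+2/n$ or $\mathcal L=0$. There are positive constants $\bar\fe,\omega,C$, depending only on $n,\ga,\mu,\lambda,\Omega$ and finitely many $M_k$, such that for $\fe\le\bar\fe$ problem \eqref{ns} has a unique global regular solution. For $s\ge2$ it satisfies
\begin{equation}\label{decay}
\vr+|\na v|\le C,\qquad \|q\|_{L^2(\Omega_s)}+h(s)\le C\fe^{1/8}e^{-\omega\tau}.
\end{equation}
\end{thm}

\begin{rmk}
Let $f$ be smooth and positive on $(0,\infty)$, with $f(\xi)=\xi^p$ near $0$ for some $p\ge0$, and $f=1$ on $[1,\infty)$. For $r\le d_0$, the density $\vr_0=f(\phi_0/r)$ satisfies $T_i\log\vr_0=0$ and $\|\vr_0-1\|_{L^2}\le Cr^{1/2}$. It is therefore admissible for small $r$, and so are its products with smooth functions close to $1$. The choice $p=0$ gives a density jump. The choice $p=1/(\ga-1)$ gives a physical vacuum, and $\rho^{\ga-1}$ then stays comparable to the distance to $\Gamma(t)$ at each time, since the flow is bi-Lipschitz. No compatibility condition is imposed.
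\end{rmk}

In the original variables we obtain the following description.

\begin{thm}\label{orig}
Under the assumptions of Theorem \ref{main}, put $r(t)=\fe^{1/8}(1+t/t_*)^{-\omega}$. There is $\eta_\infty\in C(\overline\Omega)$, whose restriction to $\Gamma$ is a $C^1$ embedding within $C\fe^{1/8}$ of the inclusion, such that for $t\ge t_*$
\begin{align*}
&\|a^{-1}Q^Tx(t,\cdot)-\eta_\infty\|_{C(\overline\Omega)}+\|a^{-1}Q^Tx(t,\cdot)-\eta_\infty\|_{C^1(\Gamma)}\le Cr(t),\\
&a^{-n/2}\,\|\delta^{-1}a^n\rho-1\|_{L^2(\Omega(t))}\le Cr(t),\\
&\|u-(a'/a)x-Q'Q^Tx\|_{L^\infty(\Omega(t))}\le Ca'(t)\,r(t).
\end{align*}
If also $\rho_0^\ga\in H^1(\Omega)$, as in the examples above, the solution is strong: $u(t)\in H^2(\Omega(t))$ and $\rho^\ga(t)\in H^1(\Omega(t))$ for all $t>0$.
\end{thm}

The condition on $\ga$ and $\mathcal L$ is necessary for this behavior.

\begin{thm}\label{sharp}
Let $\ga\ge1+2/n$ and $\mathcal L\ne0$. There is no global regular solution for which $\Omega_s$ and $\vr$ stay bounded and $\|\vr-1\|_{L^2(\Omega_s)}\to0$.
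\end{thm}

We do not decide whether solutions exist globally in the case of Theorem \ref{sharp}.

\section{Proof of Theorem \ref{main}}\label{s3}
The theorem will follow from the local theory in Lemma \ref{local} and the next proposition.

\begin{prop}\label{apriori}
There are $\theta,\bar\fe,\omega,C>0$ with the following property. Let $\fe\le\bar\fe$ and $s_1\ge2$. Suppose that a regular solution on $0\le s\le s_1$ satisfies
\begin{equation}\label{boot}
h(s)\le\theta\quad(2<s\le s_1),\qquad \int_2^{s_1}\ep h\,ds\le\theta .
\end{equation}
Then \eqref{decay} holds and $|\cG|_7\le Ce^{C\tau}$ for $2\le s\le s_1$.
\end{prop}

Until the last step, $C$, $c$ and the constants in $\les$ are independent of $\fe$, $\theta$, $s_1$ and the order $k$ of differentiation. Constants that may depend on $k$ are written $C_k$. We assume \eqref{boot} and take $\theta$ and $\fe$ small. Note that $\ep\le\ep_0\les\fe$ and $D\ep=-\beta\ep^2$.

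\subsection{Preliminaries}
We first record the regularity of $N$. With $J=\det\na\eta$,
\[
N\circ\eta=\frac{(\cof\na\eta)N_0}{\big(|(\cof\na\eta)N_0|^2+J^2(1-|N_0|^2)\big)^{1/2}} .
\]
The vector $(\cof\na\eta)N_0$ does not change when a matrix $e\otimes N_0$ is added to $\na\eta$. It therefore depends only on $N_0$ and $T\eta$. The gradient of $(1-|N_0|^2)J^2$ involves only $J$ and $TJ$, by \eqref{id1} below at $s=0$. Hence $N$ is Lipschitz and all $T^\al\na N$ are bounded, for each $s>0$. Moreover, with $w=(\na\eta)^{-T}N_0$,
\begin{equation}\label{ZT}
Z=\Big(P(\na\eta)^{-T}+\frac{w\otimes N_0}{|w|^2+1-|N_0|^2}\Big)T,
\end{equation}
and the same formula for $\eta^{-1}$ expresses $T$ through $Z$. The $Z_i$ are Lipschitz fields tangent to $\pl\Omega_s$ and to $\{\phi=d_0\}$, so $Z_i\vt=D\vt=0$. We interpret $Z_if$ as $\dv(fZ_i)-f\dv Z_i$. The identities below are computed for smooth $f$ and extend to our functions by Friedrichs' commutator lemma.

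Let $\ell=\log\vr$ and
\[
\bu=(\ep,\vt,y,N,\vr,q,v,\na v),\qquad \bg=(\na N,Z\ell).
\]
By Lemma \ref{local} and the preceding formulas, the solution exists for $0\le s\le2$. There $\eta=\mathrm{id}+O(\ep_0)$ in $W^{1,\infty}$, and
\begin{equation}\label{start}
|\bu|_k(2)+|\bg|_k(2)\le C_k\qquad\text{for every }k.
\end{equation}

Put $e^{2g}=|\na\phi|^2+\chi(\phi)$, so that $\na\phi=e^gN$ and $1-|N|^2=\chi(\phi)e^{-2g}$. From $D\phi=0$ and $[D,\pl_j]=-\ep\pl_jv^l\pl_l$ we get
\begin{gather}
DN_i=-\ep N\cdot Z_iv,\qquad D(g-\ell)=\ep Z_iv^i,\qquad D\ell=-\ep(F+q)/\nu,\label{ode}\\
[D,Z_i]=\ep\fc_{ij}Z_j,\qquad \fc_{ij}=-Z_iv^j+N_i\,N\cdot\big(\vt\pl_jv+(1-\vt)Z_jv\big).\label{comm}
\end{gather}
In \eqref{comm} we used that $P^2=P$ where $\vt=0$. In particular,
\begin{equation}\label{Zl}
DZ_i\ell+\ep\frac\ga\nu\vr^\ga Z_i\ell=-\frac\ep\nu Z_iF+\ep\fc_{ij}Z_j\ell .
\end{equation}
The following identities are algebraic:
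\begin{subequations}\label{id}
\begin{align}
&\na f=Zf+N(N\cdot\na f),\qquad (1-|N|^2)\na f=(1-|N|^2)Zf+N(N\cdot Zf),\label{id1}\\
&\pl_k(\sigma N)_i=N_k(\dv\sigma)_i+(N_jZ_k-N_kZ_j)\sigma_{ij}+\sigma_{ij}\pl_kN_j,\label{id2}\\
&F=N\cdot\sigma N+2\mu'Z_iv^i+(1-|N|^2)(\lambda'\dv v-q).\label{id3}
\end{align}
\end{subequations}
For $|N|\le1$ the linear map $G\mapsto(GP,(\bS G)N)$ is injective. Indeed, if $GP=0$ and $G\neq0$, then $|N|=1$ and $G=e\otimes N$, so $e\cdot(\bS G)N=\bS G:G>0$. The map has a left inverse $\Phi(N)$ that is smooth on the closed unit ball, and
\begin{equation}\label{grad}
\na v=\Phi(N)(Zv,\ \sigma N+qN).
\end{equation}

We next explain how to differentiate the boundary value problem. Let $\na Z_i$ be the Jacobian matrix of the field $Z_i$, and set $\na Z_0=\ep\na v$, $\dv Z_0=\ep\dv v$. For a vector $f$ and a matrix $\Sigma$ define
\[
\fL_if=Z_if+f\dv Z_i,\qquad \fL_i\Sigma=Z_i\Sigma+\Sigma\dv Z_i-\Sigma(\na Z_i)^T .
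\]
Then
\begin{equation}\label{lie}
\int f\cdot\psi+\Sigma:\na\psi=0\ \ \forall\psi\in H^1\quad\Longrightarrow\quad\int\fL_if\cdot\psi+\fL_i\Sigma:\na\psi=0\ \ \forall\psi\in H^1 .
\end{equation}
For $i\ge1$, test with $-Z_i\psi$ and integrate by parts. For $i=0$, differentiate in $s$ with a test function satisfying $D\psi=0$. We shall also use
\begin{equation}\label{gradZ}
\na Z^\al f=\big(Z_{\al_1}+(\na Z_{\al_1})^T\big)\cdots\big(Z_{\al_k}+(\na Z_{\al_k})^T\big)\na f .
\end{equation}

\subsection{Pointwise estimates}
\begin{lem}\label{low}
The following hold uniformly for $0\le s\le s_1$.
\begin{enumerate}
\item[(i)] We have $\vr\les1$. On $\{\phi>d_0\}$, the quantities $\vr^{\pm1}$, $e^{\pm g}$ and $(\na\eta)^{\pm1}$ are bounded.
\item[(ii)] The differential of $\eta$ along the surfaces $\{d=r\}$, $0\le r\le2d_0$, is within $C(\theta+\fe)$ of the inclusion, and $|\eta-z|\les\theta+\fe$.
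\item[(iii)] For $w\in H^1(\Omega_s)$,
\begin{equation}\label{korn}
\|w\|_{H^1}^2\les\int\bS\na w:\na w+\Big|\int\vr w\Big|^2+\Big|\int\vr\,w\wedge y\Big|^2 .
\end{equation}
\item[(iv)] For $s\ge2$ we have $|\bu|_1+|\bg|_0\les1$ and $|\fc|_0\les h$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\le2$, (i), (ii) and (iv) follow from Lemma \ref{local} and \eqref{start}. For $s\ge2$ we integrate along trajectories and use $\int h\,d\tau\le\theta$.

By \eqref{grad}, $\vt|\na v|\les h$, and hence $|\fc|\les h$. The last equation in \eqref{ode} gives $D\ell\le\ep h/\nu$ where $\vr\ge1$, so $\vr\les1$. On $\{\phi>d_0\}$ we have $|D\ell|+|Dg|\les\ep h$ and $D\na\eta=\ep\na v\,\na\eta$. This proves (i).

A transported tangent vector $e$ to a level surface of $\phi$ satisfies $De=\ep(\na v)e=\ep(Zv)e$, because $Pe=e$. Together with $D\eta=\ep v$ this proves (ii).

It follows that $\eta|_\Gamma$ extends to a diffeomorphism that is $C^1$-close to the identity. By degree theory this diffeomorphism maps $\Omega$ onto $\Omega_s$. Korn's inequality modulo rigid motions thus holds uniformly on $\Omega_s$. Since $\vr\les1$ and $\int\vr\ge|\Omega|/2$, the $L^2(\vr\,dy)$ norm is uniformly equivalent to any fixed norm on rigid motions. Also $\bS G:G\ge c|G+G^T|^2$. This gives (iii).

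Let $f$ be any of $ZN$, $Z\ell$ and $Z(g-\ell)$. By \eqref{ode}--\eqref{Zl}, and because the damping term in \eqref{Zl} has a good sign,
\[
D|f|\le C\ep h(1+|f|).
\]
So $ZN$, $Z\ell$ and $Zg$ are bounded. To control the remaining derivative of $N$, we use that $e^gN$ is a gradient. This gives $\pl_iN_j-\pl_jN_i=N_iZ_jg-N_jZ_ig$, and therefore
\[
(N\cdot\na)N=\tfrac12\na|N|^2+|N|^2Zg-N(N\cdot Zg),\qquad \na|N|^2=-\chi'(\phi)e^{-g}N+2(1-|N|^2)\na g .
\]
Both are bounded, by (i) and \eqref{id1}. Thus $|\na N|\les1$. Now \eqref{grad} bounds $\na v$, the evolution equations bound $D(y,N,\vr,q)$, and \eqref{grad} again bounds $|\na v|_1$.
\end{proof}

In particular, the inequalities of Lemma \ref{calc} hold uniformly on all windows. Define
\[
\sE_k=1+\|\bu\|_k+\|\bg\|_{k-1},\qquad \sT_k=1+\|(y,N,\vr,q)\|_k+\|\bg\|_{k-1}.
\]
We assign the order $|\al|$ to $Z^\al\bu$ and the order $|\al|+1$ to $Z^\al\bg$. A \emph{term of order $k$} is a smooth function of $\bu$ times a product of such factors of total order at most $k$. For $k\ge2$, Lemmas \ref{calc} and \ref{low} imply three rules.
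\begin{itemize}
\item A term of order $k$ has $\|\cdot\|_0\le C_k\sE_k$.
\item If each of its factors has order less than $k$, it has $\|\cdot\|_0\le C_k\sE_{k-1}$. We then call it \emph{lower order}.
\item $\sE_{k-1}\le C_k\sE_k^{1-1/k}$.
\end{itemize}
For the second rule, note that a product of two or more factors of positive order carries at most $k-2$ derivatives of the bounded functions $Z_i\bu$ $(0\le i\le n)$ and $\bg$.

\subsection{Energy estimates}
Let $\cI=\int\vr\,y\otimes y\,dy$, which is uniformly positive definite, and let $L=W\cI+\cI W$. Conservation of angular momentum gives
\begin{equation}\label{L}
L=t_*\delta^{-1}e^{(1-2\ka)\tau}Q^T\mathcal LQ,\qquad \pl_\tau L=(1-2\ka)L+LW-WL,\qquad |L(0)|\les\fe .
\end{equation}

\begin{lem}\label{rot}
Put $\iota=\ep(1+|L|)^2$. There is $\omega_0>0$ such that $\iota\les\fe e^{-\omega_0\tau}$. Moreover $|\cR|\les\iota(1+|v|+\|v\|_{L^2})$, and for $s\ge2$ and $k\ge1$ we have $\|\cR\|_k\le C_k\iota\sE_k$.
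\end{lem}

\begin{proof}
We have $\ep|L|^2=\ep_0|L(0)|^2e^{(1-(n+2)\ka)\tau}$. This vanishes if $\mathcal L=0$ and decays if $\ga<1+2/n$, which proves the first claim.

Let $m=1+|L|$ and $\Xi=(\ep,\ep m,1/m,L/m,\cI)$. The vector $\Xi$ is bounded, and $W/m$ is a smooth function of it. Also $\pl_s\cI=\ep\Theta$ with $\Theta=\int\vr(v\otimes y+y\otimes v)$. By \eqref{L}, each of $\pl_s\Xi$, $\pl_s\iota/\iota$, $B_0/\iota$ and $B_1/\iota$ is a smooth function of $\Xi$ and an affine function of $\Theta$. This gives the pointwise bound. Since $\pl_s^j\int\vr f=\int\vr D^jf$, we have $\|\Theta\|_k\le C_k\sE_k$. The product estimate \eqref{prod} and induction on $k$ give $\|(B_0,B_1)\|_k\le C_k\iota\sE_k$, and then the last claim.
\end{proof}

\begin{lem}\label{energy}
There is $\omega_1\in(0,\omega_0]$ such that, with $Y=\fe e^{-\omega_1\tau}$, we have $\|q\|_{L^2(\Omega_s)}\les Y$ for $0\le s\le s_1$, and $\|(v,\na v)\|_0\les Y$ for $2\le s\le s_1$.
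\end{lem}

\begin{proof}
Test \eqref{sys} with $v$. By \eqref{mom}, \eqref{korn} and Lemma \ref{rot},
\begin{equation}\label{e1}
\frac12\frac d{ds}\int\vr|v|^2+c\|v\|_{H^1}^2\le\int q\dv v+C\iota^2 .
\end{equation}
Let $H(\vr)=(\vr^\ga-1-\ga(\vr-1))/(\ga-1)$. Since $\vr\les1$, the quantities $H$, $q^2$ and $q(\vr-1)$ are all comparable to $(\vr-1)^2$. From $\vr H'-H=q$ we get $\frac d{d\tau}\int H=-\int q\dv v$. As $\ep$ is decreasing,
\begin{equation}\label{e2}
\frac d{d\tau}\int\Big(\frac\ep2\vr|v|^2+H\Big)+c\|v\|_{H^1}^2\les\iota^2 .
\end{equation}

To recover dissipation of $q$, let $\psi=\na\Delta^{-1}((\vr-1)1_{\Omega_s})$, where $\Delta^{-1}$ is the Newtonian potential in $\mathbb R^n$. Then $\dv\psi=\vr-1$ in $\Omega_s$ and $\|\psi\|_{H^1(\Omega_s)}\les\|q\|_{L^2}\les1$. In $\mathbb R^n$ we have
\[
\pl_s\big((\vr-1)1_{\Omega_s}\big)=-\ep\dv\big((\vr-1)v1_{\Omega_s}\big)-\ep1_{\Omega_s}\dv v .
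\]
Hence $\|\pl_s\psi\|_{L^2(\Omega_s)}\les\ep\|v\|_{H^1}$. With $H^1\subset L^4$ this gives $|\int\vr v\cdot D\psi|\les\ep\|v\|_{H^1}^2$. Testing \eqref{sys} with $\psi$, we obtain
\[
\frac d{d\tau}\Big(\ep\int\vr v\cdot\psi\Big)\ge c\|q\|_{L^2}^2-C\|v\|_{H^1}^2-C\iota^2 .
\]
Subtract a small multiple of this from \eqref{e2}. The resulting functional $E$ is comparable to $\ep\int\vr|v|^2+\|q\|_{L^2}^2$. It satisfies $\pl_\tau E+cE\les\iota^2$ and $E(0)\les\fe^2$. This proves the bound on $q$.

Now \eqref{e1} gives $\frac d{ds}\int\vr|v|^2+c\|v\|_{H^1}^2\les Y^2$. Since $|\pl_sY|\les\ep Y$ and $\|v(0)\|_{L^2}\les\fe$, we get $\int\vr|v|^2\les Y^2$. Integration over a window finishes the proof.
\end{proof}

\subsection{Higher-order estimates}
\begin{lem}\label{high}
There is $\Lambda>0$, independent of $k$, with the following property. For each $k\ge2$, if $\theta$ and $\fe$ are sufficiently small depending on $k$, then
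\[
\sE_k(s)\le C_ke^{\Lambda\tau}\qquad(2\le s\le s_1).
\]
\end{lem}

\begin{proof}
A star denotes the supremum over $[2,s]$.

\emph{Step 1: the velocity.} Let $|\al|=k$ and $w=Z^\al v$. By \eqref{lie},
\begin{equation}\label{weq}
\vr(Dw+R_2)=\dv(\bS\na w+R_1),\qquad(\bS\na w+R_1)\cN=0,
\end{equation}
where $R_1=\fL^\al\sigma-\bS\na w$ and $R_2=\vr^{-1}\fL^\al(\vr(Dv+\cR))-Dw$.

Expand $\fL^\al\sigma$ and \eqref{gradZ}. Apart from $Z^\al\sigma$ and $Z^\al\na v$, a factor of order $k$ can arise only when the first $k-1$ derivatives all fall on $\na Z_{\al_k}$. This produces a number of terms that is independent of $k$. Each is a function of $\bu$, bounded independently of $k$, times a derivative of $\na N$ of length $k-1$. All other terms are lower order. Hence
\begin{equation}\label{R1}
\|R_1\|_0+\|\na w-Z^\al\na v\|_0\le C\sT_k+C_k\sE_{k-1}.
\end{equation}

Next, $\fL_i(\vr f)=\vr(Z_i+b_i)f$ with $b_i=Z_i\ell+\dv Z_i$. Here $b_0=0$, and the other $b_i$ are terms of order one. There are two cases.

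Suppose that $\al$ contains a spatial letter. The terms of $R_2$ that contain some $b_i$ carry at most $k-1$ derivatives of the bounded functions $b_i$, $Dv$ and $\cR$. The commutator $[Z^\al,D]v$ consists of terms of order $k$, by \eqref{comm}. So $\|R_2\|_0\le C_k\sE_k$. On the other hand, write $w=Z^{\al'}Z_iD^jv$ with $i\ge1$. By \eqref{gradZ}, $Z_iD^jv=P_{il}\pl_lD^jv$ consists of terms of order $j$. Thus $\|w\|_0\le C_k\sE_{k-1}$.

Suppose that $w=D^kv$. Then $R_2=D^k\cR$, so $\|R_2\|_0\le C_k\iota\sE_k$. Differentiate \eqref{mom} $k$ times and use $Dy=\ep v$. This shows that $\int\vr w=0$ and that $\int\vr\,w\wedge y$ is an integral of lower order terms.

Test \eqref{weq} with $w$ and use \eqref{korn}. In both cases,
\[
\frac d{ds}\int\vr|w|^2+c\|w\|_{H^1}^2\le r(s),\qquad \int_{s-1}^s|r|\,ds'\le C\sT_k^2+C_k\sE_{k-1}\sE_k+C_k\fe\sE_k^2 .
\]
Since $\int\vr|w|^2\les\|w\|_{H^1}^2$, we first obtain $\int\vr|w|^2\le C_k+C(\int_{s-1}^s|r|)^*$. Integration over a window then gives the same bound for $\|w\|_0^2+\|\na w\|_0^2$. Take the maximum over $\al$ and use \eqref{R1}:
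\[
(\sE_k^*)^2\le C_k+C(\sT_k^*)^2+C_k\sE_{k-1}^*\sE_k^*+C_k\fe(\sE_k^*)^2 .
\]
The last two terms are absorbed, because $\sE_{k-1}\le C_k\sE_k^{1-1/k}$ and $\fe$ is small. Therefore
\begin{equation}\label{ET}
\sE_k^*\le C\sT_k^*+C_k .
\end{equation}

\emph{Step 2: the transported quantities.} Below, $\Psi$ denotes smooth functions of $\bu$. By \eqref{sys}, \eqref{ode} and \eqref{comm},
\[
D(y,N,\vr,q)=\ep\Psi,\qquad D\bg=\ep(\Psi\,Z\na v+\Psi\,\bg).
\]
Let $f$ be $Z^\al(y,N,\vr,q)$ with $|\al|\le k$, or $Z^\al\bg$ with $|\al|\le k-1$. When $Z^\al$ acts on the right-hand sides, the number of terms with a factor of order $k$ is again independent of $k$, and so are the bounds on their coefficients. The commutator $[D,Z^\al]$ gives at most $C_k$ further such terms, but each has the coefficient $\ep\fc$, and $|\fc|\les\theta$ for $s>2$. Using \eqref{start} at $s=2$, we find
\[
\|Df\|_0\le\ep(C+C_k\theta)\sE_k+C_k\ep\sE_{k-1}\le\ep(C\sT_k^*+C_k),
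\]
provided $C_k\theta\le1$. Also
\[
\frac d{ds}\|f\|_{L^2(\Omega_s)}\le\|Df\|_{L^2(\Omega_s)}+C\ep\|f\|_{L^2(\Omega_s)}.
\]
Integrate from $s=1$ and cover the interval by unit windows. The last two windows contribute at most $C\ep_0\sT_k^*+C_k$, and the first of these terms is absorbed. Thus
\[
\sT_k^*(s)\le C_k+\int_2^s(C\sT_k^*+C_k)\,\ep\,ds'.
\]
Since $\ep\,ds=d\tau$, Gronwall's inequality and \eqref{ET} prove the lemma.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition \ref{apriori}]
The constants $\Lambda$ and $\omega_1$ are now fixed. Choose $K\ge11$ so large that
\[
1-\frac{1+\Lambda/\omega_1}{K}\ge\frac12,\qquad \frac16-\frac{1/6+\Lambda/\omega_1}{K-4}\ge\frac18 .
\]
Then choose $\theta$ and $\bar\fe$ so that Lemma \ref{high} holds for $k=K$. It gives $\sE_K\le C_Ke^{\Lambda\tau}\le C_KY^{-\Lambda/\omega_1}$.

Compute $\na Zv$ from \eqref{gradZ}, and compute $\na(\sigma N)$ and $\na F$ from \eqref{id} with $\dv\sigma=\vr(Dv+\cR)$. We find that $\na\cG$ is a linear combination of
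\begin{equation}\label{list}
\na v,\quad q,\quad Z\na v,\quad Zq,\quad Dv,\quad \cR .
\end{equation}
The coefficients are smooth functions of $(N,\vr)$, except that those of $\na v$ and $q$ may also contain one factor $\na N$. This has two consequences.

First, by \eqref{gradZ} and Lemma \ref{rot}, $\|\na Z^\al\cG\|_0\le C_K\sE_K$ for $|\al|\le K-1$. Apply \eqref{sob} at each time and the one-dimensional Sobolev inequality along trajectories. This gives
\begin{equation}\label{Ghigh}
|\cG|_{K-4}\le C_K\sE_K\le C_Ke^{\Lambda\tau}.
\end{equation}
Second, by \eqref{logc} and Lemmas \ref{rot} and \ref{energy},
\[
\|\cG\|_0+\|\na\cG\|_0\les\|(v,\na v,q)\|_1+\iota\le C_KY^{1-1/K}\sE_K^{1/K}\le C_KY^{1/2}.
\]
Since $|\cG|_1\les1$, \eqref{sob2} gives $|\cG|_0\le C_KY^{1/6}$. Interpolating with \eqref{Ghigh}, we obtain
\begin{equation}\label{Glow}
|\cG|_1\le C_KY^{1/8}.
\end{equation}

It remains to bound $\vt q$. On the first window, $|\vt q|_0\les\fe$ and $|\vt q|_2\les1$, so $|\vt q|_1\les\fe^{1/2}$. The region $\{\phi>d_0\}$ is invariant under the flow, and $\vr\ge c$ there. We have $Dq=-\ep\ga\vr^\ga(F+q)/\nu$, and in \eqref{Zl} the term with $\fc$ is absorbed by the damping. Hence, for $s\ge2$ in that region,
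\[
D(|q|+|Z\ell|)+c\ep(|q|+|Z\ell|)\les\ep|F|_1 .
\]
Together with \eqref{Glow} and $Zq=\ga\vr^\ga Z\ell$, this gives $|\vt q|_1\le C_K\fe^{1/8}e^{-\omega\tau}$ for some $\omega\in(0,\omega_1/8]$. This proves \eqref{decay}. The bound on $|\cG|_7$ is contained in \eqref{Ghigh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $[0,s_{\max})$ be the maximal interval of existence. By Lemma \ref{local}, $s_{\max}>2$. The function $h$ is continuous. Assumption \eqref{boot} is empty for $s_1=2$, and for small $\fe$ the estimate \eqref{decay} improves it by a factor $1/2$. So \eqref{decay} and the bound on $|\cG|_7$ hold on $[2,s_{\max})$.

Suppose $s_{\max}<\infty$. Along trajectories,
\[
D\na\eta=\ep\na v\,\na\eta,\qquad DN_i=-\ep N\cdot Z_iv,\qquad Dq=-\ep\ga(1+q)\dv v .
\]
By \eqref{grad}, this is a closed system of ordinary differential equations for $(\na\eta,N,q)$ driven by $\cG$. Since $\na v$ is bounded, so are $(\na\eta)^{\pm1}$. Apply $Z^\al$ for $|\al|=1,\dots,7$ in turn and use \eqref{comm}. At each order the system is linear in the highest derivatives, with bounded coefficients and sources. Thus $|(\na\eta,N,q,\na v)|_7$ is bounded on $[2,s_{\max})$. By \eqref{ZT}, the same holds for $T$-derivatives.

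The domains $\Omega_s$ are uniformly $C^1$-close to $\Omega$, so the maps $\eta(s,\cdot)$ are uniformly bi-Lipschitz and Korn's inequality is uniform. Lemma \ref{local} therefore restarts the solution from any time in $[2,s_{\max})$, for a fixed positive length of time. This contradicts maximality. Uniqueness is part of Lemma \ref{local}.
\end{proof}

\section{Proofs of Theorems \ref{orig} and \ref{sharp}}\label{s4}
\begin{proof}[Proof of Theorem \ref{orig}]
For small $\fe$, the condition $t\ge t_*$ implies $s\ge2$. We have $\pl_\tau\eta=v$, and $\pl_\tau(\pl_e\eta)=(Zv)\pl_e\eta$ for every vector $e$ tangent to $\Gamma$. By \eqref{decay} both are integrable in $\tau$. This gives $\eta_\infty$ and the first estimate. Its closeness to the inclusion follows from $\eta=\mathrm{id}+O(\ep_0)$ at $s=2$. The other two estimates follow from \eqref{change}, \eqref{decay} and $|\vr-1|\le|q|$.

Let $\rho_0^\ga\in H^1$. By \eqref{list} and Lemma \ref{local}, $F\circ\eta$ is locally integrable in time, including at $t=0$, with values in $H^1\cap L^\infty$. Take difference quotients in $z$ in the equation $\pl_\tau(q\circ\eta)=-\frac\ga\nu\big((1+q)(F+q)\big)\circ\eta$. Gronwall's inequality gives $q\in H^1$. Since $\cG\in H^1$ for $t>0$, \eqref{grad} gives $\na v\in H^1$.
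\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose such a solution exists. Put $\xi=1+t/t_*$, $\mathfrak m=\int\vr_0$ and $\mathcal J(t)=\int\rho|x|^2$. Testing the momentum equation with $x$ gives
\[
\tfrac12\mathcal J''=\int\rho|u|^2+n\int\rho^\ga-n\zeta\frac d{dt}|\Omega(t)| .
\]
In this proof constants may depend on the solution. The hypotheses imply
\[
\mathcal J\le C\xi^{2\ka},\qquad |\Omega(t)|=(\mathfrak m+o(1))\xi^{n\ka},\qquad \int\rho^\ga=\delta^\ga(\mathfrak m+o(1))\xi^{n\ka-1}.
\]
Since $\delta^\ga t_*=n\ka\zeta$, the time integrals of the last two terms in the identity cancel up to $o(\xi^{n\ka})$. By the Cauchy--Schwarz inequality, $\int\rho|u|^2\ge c|\mathcal L|^2/\mathcal J\ge c\xi^{-2\ka}$. Hence
\[
\mathcal J'\ge c\xi^{1-2\ka}-o(\xi^{n\ka})-C .
\]
The condition $\ga\ge1+2/n$ means $1-2\ka\ge n\ka$. So $\mathcal J\ge c\xi^{2-2\ka}$ for large $t$. As $\ka<1/2$, this contradicts $\mathcal J\le C\xi^{2\ka}$.
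\end{proof}

\setcounter{equation}{0}
\setcounter{thm}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thethm}{A.\arabic{thm}}
\section*{Appendix}

\noindent\textbf{Interpolation inequalities.}

\begin{lem}\label{calc}
Under the bounds of Lemma \ref{low}, for $0\le j\le k$ and $|\al_1|+\dots+|\al_r|\le k$,
\begin{gather}
\|f\|_j\le C_k\|f\|_0^{1-j/k}\|f\|_k^{j/k},\qquad |f|_j\le C_k|f|_0^{1-j/k}|f|_k^{j/k},\label{logc}\\
\|Z^{\al_1}f_1\cdots Z^{\al_r}f_r\|_0\le C_{k,r}\sum_i\|f_i\|_k\prod_{l\ne i}|f_l|_0,\label{prod}\\
\|f\|_{L^\infty(\Omega_s)}^2\les\sum_{|\al|\le2}\|Z^\al f\|_{L^2(\Omega_s)}\sum_{|\al|\le2}\|Z^\al f\|_{H^1(\Omega_s)},\label{sob}\\
|f|_0\les(\|f\|_0+\|\na f\|_0)^{1/3}|f|_1^{2/3}.\label{sob2}
\end{gather}
The words in \eqref{sob} are spatial. Inequality \eqref{sob} also holds for the fields $T_i$ on $\Omega$.
\end{lem}

\begin{proof}
For $i\ge1$ the flow of $Z_i$ preserves $\Omega_s$, and the flow lines of $Z_0$ cross each window in unit time. All these flows have uniformly bounded Jacobians for unit time. Apply the one-dimensional Gagliardo--Nirenberg inequality on flow lines, then Fubini's theorem and H\"older's inequality. On $\mathcal O_s$ this gives
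\[
\|Z_if\|_{L^p}^2\le C_{p_1,p_2}\|f\|_{L^{p_1}}\big(\|f\|_{L^{p_2}}+\|Z_i^2f\|_{L^{p_2}}\big),\qquad \frac2p=\frac1{p_1}+\frac1{p_2}.
\]
Let $A_j=\max_{|\al|\le j}\|Z^\al f\|_{L^{p(j)}}$, where $p(j)$ is $2$, $\infty$ or $2k/j$. In each case $A_j^2\le C_kA_{j-1}A_{j+1}$. The first two cases give \eqref{logc}. The third, with H\"older's inequality, gives \eqref{prod}.

Let $\Sigma_r=\{\phi=r\}$ with $0<r\le2d_0$. On $\Sigma_r$ we have $|N|\ge c$. The divergence theorem for $f^2N$ on $\{\phi>r\}$ gives
\[
\|f\|_{L^2(\Sigma_r)}^2\les\|f\|_{L^2(\Omega_s)}\|f\|_{H^1(\Omega_s)}.
\]
The tangential gradient on $\Sigma_r$ is bounded by $|Zf|$. On $\{\phi>2d_0\}$ the full gradient is bounded by $C|Zf|$. All these sets are uniformly bi-Lipschitz images, in the intrinsic metric, of a compact family of smooth sets of dimension at most three. The embeddings $W^{1,4}\subset L^\infty$ and $H^1\subset L^4$, the second applied to $f$ and $Zf$, give \eqref{sob}.

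The corresponding space-time sets in $\mathcal O_s$ have dimension at most four. On each of them, $f$ has Lipschitz norm at most $C|f|_1$ and $L^2$ norm at most $C(\|f\|_0+\|\na f\|_0)$. Interpolation between these two norms gives \eqref{sob2}.
\end{proof}

\noindent\textbf{Local existence.}
From here on $t$ denotes the physical time divided by $\ep_0t_*$, and $U=t_*u\circ x$. When $t$ is measured from the initial time, $s=((1+\ep_0t)^\beta-1)/(\beta\ep_0)$, so $s=t+O(\ep_0)$ on bounded intervals. Problem \eqref{ns} reads
\begin{equation}\label{lag}
\pl_tx=\ep_0U,\qquad \vr_0\pl_tU=\dv\Sigma\ \text{ in }\Omega,\qquad\Sigma\cN=0\ \text{ on }\Gamma,
\end{equation}
where
\[
\Sigma=\mathcal A(\na x)\na U-\vr_0^\ga(\det\na x)^{-\ga}\cof\na x,\qquad \mathcal A(\na x)G=\bS\big(G(\na x)^{-1}\big)\cof\na x .
\]
We add the field $T_0=t\pl_t$, which commutes with the $T_i$.

\begin{lem}\label{local}
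Let $\vr_0$ satisfy \eqref{data} and $\vr_0\ge1/2$ on $\{d>d_0\}$, and let $\ep_0\le1$. Let $x_0$ be an orientation-preserving bi-Lipschitz map of $\Omega$ onto a Lipschitz domain, and suppose that all $T^\al(\na x_0,U_0,\na U_0)$ are bounded. Let $R$ bound these derivatives for $|\al|\le7$, the bi-Lipschitz constant of $x_0$ and the Korn constant of $x_0(\Omega)$.

There is $c(R)>0$ such that, if $t_1\le3$ and $\ep_0t_1^{5/8}\le c(R)$, then \eqref{lag} has a unique regular solution on $[0,t_1]$ with data $(x_0,U_0)$. For all words $\al$ with letters in $\{0,\dots,n\}$,
\[
\|T^\al(U,\na U)(t)\|_{L^\infty}\le C_{|\al|}t^{-3/8},\qquad\|\vr_0\pl_tU(t)\|_{L^2}\le Ct^{-5/8}.
\]
Each constant depends only on finitely many bounds for the data, and not on $\ep_0$ or $t_1$.
\end{lem}

\begin{proof}
\emph{Step 1: a linear estimate.} Let $\mathcal A_0=\mathcal A(\na x_0)$ and consider
\begin{equation}\label{lin}
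\vr_0\pl_tw-\dv(\mathcal A_0\na w+G)=t^{-1}\vr_0H,\qquad(\mathcal A_0\na w+G)\cN=0,\qquad w(0)=0 .
\end{equation}
With norms taken over $(0,t_1)\times\Omega$, set
\[
[G]=\max_{|\al|\le7}\|t^{-3/8}T^\al G\|_{L^2}+\max_{|\al|\le3}\|t^{3/8}T^\al G\|_{L^\infty},\qquad \langle H\rangle=\max_{|\al|\le7}\|t^{-7/8}\sqrt{\vr_0}\,T^\al H\|_{L^2}.
\]
We claim that
\begin{equation}\label{linest}
[\na w]+\langle w\rangle\les[G]+\langle H\rangle .
\end{equation}
By Korn's inequality, $\|w\|_{H^1}^2\les\int\mathcal A_0\na w:\na w+\int\vr_0|w|^2$. So Lions' theorem applies in $H^1\subset L^2(\vr_0dz)$. Testing with $t^{-3/4}w$ gives
\begin{equation}\label{lin0}
\|t^{-3/8}\na w\|_{L^2}+\|t^{-7/8}\sqrt{\vr_0}\,w\|_{L^2}\les\|t^{-3/8}G\|_{L^2}+\|t^{-7/8}\sqrt{\vr_0}\,H\|_{L^2}.
\end{equation}

Say that $\al'$ precedes $\al$ if it is shorter, or has the same length and fewer spatial letters. Differentiate \eqref{lin} using \eqref{lie} for the $T_i$, and using $T_0+1$ for the letter $0$. Note that $(T_0+1)\pl_t=\pl_tT_0$ and $\pl_t=t^{-1}T_0$. We find that $T^\al w$ solves \eqref{lin} with
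\begin{equation}\label{Ga}
\begin{aligned}
G_\al&=T^\al G+\sum_{|\al'|<|\al|}\big(k_{\al'}T^{\al'}G+k'_{\al'}\na T^{\al'}w\big),\\
H_\al&=\sum_{|\al'|\le|\al|}l_{\al'}T^{\al'}H+\sum_{\al'\text{ precedes }\al}l'_{\al'}T^{\al'}w .
\end{aligned}
\end{equation}
The coefficients and all their $T$-derivatives are bounded, by \eqref{data}. To justify the differentiation, approximate $G$ and $H$ by functions that are smooth in $t$ and vanish near $t=0$, and take difference quotients along the flows of the $T_i$. Induction in this order, using \eqref{lin0}, bounds the $L^2$ parts of \eqref{linest}.

Normalize $[G]+\langle H\rangle=1$ and let $\Sigma_0=\mathcal A_0\na w+G$. The Sobolev inequality in the variable $\log t$ gives, at each time,
\[
\|T^\al(\na w,\Sigma_0)\|_{L^2}\les t^{-1/8}\quad(|\al|\le6),\qquad\|T^\al\dv\Sigma_0\|_{L^2}\les t^{-5/8}\quad(|\al|\le5).
\]
By \eqref{id2} and \eqref{sob},
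\[
\|T^\al(Tw,\Sigma_0N_0)\|_{L^\infty}\les(t^{-1/8}t^{-5/8})^{1/2}=t^{-3/8}\qquad(|\al|\le3).
\]
As in \eqref{grad}, $\na w$ is a linear function of $Tw$ and $\Sigma_0N_0-GN_0$, with coefficients that are smooth in $(N_0,\na x_0)$. This proves \eqref{linest}.

\emph{Step 2: contraction.} Given $w$, set
\[
U=U_0+w,\qquad E=\ep_0\int_0^t\na U\,dt',\qquad \na x=\na x_0+E,\qquad G(w)=\Sigma-\mathcal A_0\na w .
\]
Then $G(w)$ is $(\mathcal A(\na x)-\mathcal A_0)\na w$ plus a smooth function of $(\na x,\na U_0,\vr_0^\ga)$. Since $T_0\int_0^t=\int_0^t(T_0+1)$, at each time
\[
\|T^\al E\|_{L^2}\les\ep_0t^{7/8}[\na U]\quad(|\al|\le7),\qquad\|T^\al E\|_{L^\infty}\les\ep_0t^{5/8}[\na U]\quad(|\al|\le3).
\]
In a product carrying at most seven derivatives, at most one factor carries more than three. Hence, on a ball $[\na w]\le R_1$ and for $\ep_0t_1^{5/8}$ small,
\[
[G(w)]\le C+C(R_1)\ep_0t_1^{5/8},\qquad[G(w)-G(\tilde w)]\le C(R_1)\ep_0t_1^{5/8}[\na(w-\tilde w)],
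\]
where $C$ is independent of $R_1$. By \eqref{linest}, solving \eqref{lin} with $G=G(w)$ and $H=0$ defines a contraction of a suitable ball. Its fixed point solves \eqref{lag}. The map $x(t,\cdot)$ is bi-Lipschitz because $E$ is uniformly small.

\emph{Step 3: higher derivatives and uniqueness.} Let $w_j$ be the Picard iterates, with $w_0=0$. The terms of $T^\al G(w_j)$ that contain a derivative of $\na w_j$ of length $|\al|$ form the linearization of $G$ at $w_j$, applied to $T^\al w_j$. This linearization has the small norm found in Step 2, whatever $\al$ is. All other terms, including those in \eqref{Ga}, involve only words that precede $\al$. By induction on $\al$ and \eqref{linest},
\[
[\na T^\al w_{j+1}]+\langle T^\al w_{j+1}\rangle\le\tfrac12[\na T^\al w_j]+C_\al .
\]
These norms are therefore bounded uniformly in $j$, which gives the stated estimates on the whole interval.

Finally, let $(\bar x,\bar U)$ be the difference of two regular solutions with the same data. Near a time at which they agree, the energy estimate gives
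\[
\frac d{dt}\int\big(\vr_0|\bar U|^2+|\na\bar x|^2\big)\le C\big(1+\|\na U\|_{L^\infty}^2\big)\int\big(\vr_0|\bar U|^2+|\na\bar x|^2\big),
\]
where $U$ is either velocity. Since $\na U\in L^2_tL^\infty$, the solutions coincide.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ch} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 517--542.
\bibitem{CZZ} G.-Q. Chen, J. Zhang, S. Zhu, Global well-posedness of the vacuum free boundary problem for the degenerate compressible Navier--Stokes equations with large data of spherical symmetry, arXiv:2601.06620.
\bibitem{GWW} G. Gui, C. Wang, Y. Wang, Local well-posedness of the vacuum free boundary of 3-D compressible Navier--Stokes equations, arXiv:1905.09456.
\bibitem{GT} Y. Guo, I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.
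\bibitem{HJ} M. Had\v zi\'c, J. Jang, Expanding large global solutions of the equations of compressible fluid mechanics, \emph{Invent. Math.} 214 (2018), 1205--1266.
\bibitem{H1} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995), 215--254.
\bibitem{H2} D. Hoff, Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions, \emph{Comm. Pure Appl. Math.} 55 (2002), 1365--1407.
\bibitem{HXY} S. Hu, Z. Xin, Y. Yuan, Expanding solutions to the compressible Navier--Stokes equations with degenerate viscosities in spherical symmetry: global existence and inviscid limit, arXiv:2608.25394.
\bibitem{KLL} H. Kong, H.-L. Li, C. Liang, Global solutions to 3D isentropic compressible Navier--Stokes equations with free boundary, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 10 (2015), 575--613.
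\bibitem{Liu} T.-P. Liu, Compressible flow with damping and vacuum, \emph{Japan J. Indust. Appl. Math.} 13 (1996), 25--32.
\bibitem{XL} X. Liu, Global solutions to compressible Navier--Stokes equations with spherically symmetric motion and free boundary, arXiv:1612.07937.
\bibitem{LY1} X. Liu, Y. Yuan, Local existence and uniqueness of strong solutions to the free boundary problem of the full compressible Navier--Stokes equations in 3D, arXiv:1802.00127.
\bibitem{LY2} X. Liu, Y. Yuan, On the self-similar solution to full compressible Navier--Stokes equations without heat conductivity, arXiv:1811.01810.
\bibitem{LXY} T. Luo, Z. Xin, T. Yang, Interface behavior of compressible Navier--Stokes equations with vacuum, \emph{SIAM J. Math. Anal.} 31 (2000), 1175--1191.
\bibitem{SV} P. Secchi, A. Valli, A free boundary problem for compressible viscous fluids, \emph{J. Reine Angew. Math.} 341 (1983), 1--31.
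\bibitem{SS} S. Shkoller, T. Sideris, Global existence of near-affine solutions to the compressible Euler equations, \emph{Arch. Ration. Mech. Anal.} 234 (2019), 115--180.
\bibitem{TV} G. Toscani, C. Villani, On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds, \emph{J. Statist. Phys.} 98 (2000), 1279--1309.
\bibitem{ZZ} E. Zadrzy\'nska, W. Zaj\k aczkowski, On nonstationary motion of a fixed mass of a viscous compressible barotropic fluid bounded by a free boundary, \emph{Colloq. Math.} 79 (1999), no.~2.
\bibitem{Z15} H. Zeng, Global-in-time smoothness of solutions to the vacuum free boundary problem for compressible isentropic Navier--Stokes equations, \emph{Nonlinearity} 28 (2015), 331--345.
\bibitem{Z25} H. Zeng, Global existence and asymptotic equivalence to Barenblatt-type solutions for the physical vacuum free boundary problem of damped compressible Euler equations in M-D, arXiv preprint, November 2025.
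\bibitem{ZZZ} J. Zhang, L. Zhao, S. Zhu, Global well-posedness of classical solutions to the vacuum free boundary problem of the 3D degenerate compressible Navier--Stokes equations, arXiv:2612.18132.
\end{thebibliography}
\end{document}
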